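\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\BM}{\mathrm{BM}}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
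\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Image}{Im}

\begin{document}

\title{\bf On the integral cohomology of O'Grady's ten-dimensional hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the integral cohomology of every hyperk\"ahler manifold of OG10 type is torsion-free. The main case is the prime $2$. It is the order of the obstruction to a universal sheaf on O'Grady's moduli space, and the exceptional divisor of the resolution is a quotient by an involution. We express the diagonal as the degeneracy locus of a family of quaternionic operators, and we control the boundary by equivariant cohomology. We also show that the divisor of non-locally-free sheaves is a $\PP^1$-bundle over the Hilbert scheme of four points.
\end{abstract}

\centerline{\small{AMS Classification 2020: 14J42, 14F45, 14J60, 55N91}}

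\section{Introduction}

Many holomorphic symplectic varieties are obtained from quotients. Their rational cohomology can often be computed from invariants, but their integral cohomology is harder to reach. Menet \cite{Menet} developed a method for quotients by groups of prime order $p$. Like the Smith theory of Boissi\`ere, Nieper-Wisskirchen and Sarti \cite{BNS}, it is applied to manifolds whose cohomology has no $p$-torsion. So one first needs to know which hyperk\"ahler manifolds have this property.

Markman \cite{Markman2} proved that manifolds of $K3^{[n]}$ type have torsion-free cohomology, and Kapfer and Menet \cite{KM} determined the integral cohomology of the generalized Kummer fourfold. For O'Grady's ten-dimensional example \cite{OG}, the lattice $H^2$ was found by Rapagnetta \cite{Rap}, and the Betti numbers by de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS}. Recently Fu, Huang and Li \cite[Appendix]{FHL} excluded $p$-torsion for $p>10$. We settle the question for this deformation type at all primes.

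\begin{thm}\label{main}
Let $X$ be a hyperk\"ahler manifold of OG10 type. Then $H^*(X,\Z)$ is torsion-free. Hence it vanishes in odd degrees, and in degrees $0,2,\dots,20$ it is free of rank
$$1,\ 24,\ 300,\ 2899,\ 22150,\ 126156,\ 22150,\ 2899,\ 300,\ 24,\ 1.$$
\end{thm}

It suffices to treat O'Grady's original model. Let $S$ be a K3 surface with $\operatorname{Pic}S=\Z H$ and $H^2=2$. Let $M$ be the moduli space of semistable sheaves on $S$ of rank $2$ with $c_1=0$ and $c_2=4$, and let $\pi:X\to M$ be its symplectic resolution. Denote by $D$ the exceptional divisor and by $B$ the strict transform of the divisor of non-locally-free sheaves. Then $U=X\smallsetminus(B\cup D)$ is the moduli space of vector bundles. Nagai \cite{Nagai} described the fibres of $\pi(B)$ over the symmetric product $S^{(4)}$, and pointed out the difficulty of describing their strict transforms. Our proof uses the following global description.

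\begin{thm}\label{bundle}
The divisor $B$ is smooth, and the morphism $B\to S^{(4)}$ factors through a $\PP^1$-bundle $g:B\to S^{[4]}$.
\end{thm}

By Poincar\'e duality and universal coefficients, Theorem \ref{main} amounts to the vanishing of $H^i(X,\F_p)$ for all primes $p$ and all odd $i\le9$. For a class $x$ in this group, we prove:
\begin{itemize}
\item[(A)] $x_{|D}=0$;
\item[(B)] if $x_{|D}=0$, then $x_{|U}=0$;
\item[(C)] if $x_{|U}=0$, then $x=0$.
\end{itemize}
For (B) we decompose the diagonal, following an idea of Ellingsrud--Str\o mme \cite{ES} and Markman \cite{Markman1}. Markman's formula uses a Chern class which is not invariant under twisting by line bundles, so it is not available modulo $2$ in the absence of a universal sheaf. We replace it with a quaternionic degeneracy class, of the kind introduced by Koschorke \cite{Kos}, which makes sense for twisted families. To define it across $B$, we glue the universal sheaf to a constant bundle along a discriminant form, as Nikulin \cite{Nik} does for lattices.

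For (A) and (C), note that $D$ is a quotient of a manifold by an involution. We study it as in \cite{Menet} and \cite{Totaro}, by blowing up the fixed locus and using equivariant cohomology on its complement. For $p=2$ there are non-zero odd classes with support in $B\cup D$, and we have to show that each of them dies in $X$.

Section \ref{geometry} contains the geometry of $B$ and $D$, including the proof of Theorem \ref{bundle}. Section \ref{diagonal} treats the diagonal, and Section \ref{boundary} the cohomology of the boundary. Theorem \ref{main} is proved in Section \ref{proof}, which ends with some consequences.

\medskip
\noindent\textbf{Conventions.} Coefficients are in $\F_p$ unless otherwise specified. A divisor and its class have the same name. If $A$ is closed in an oriented manifold $N$, we identify $H^*_A(N)=H^*(N,N\smallsetminus A)$ with the Borel--Moore homology $H_*^{\BM}(A)$. If $A$ is a smooth divisor, the residue $\res:H^j(N\smallsetminus A)\to H^{j-1}(A)$ is $H^*(N)$-linear, and for $p=2$ it satisfies
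\begin{equation}\label{sqres}
\res(\Sq f)=(1+A)\Sq(\res f).
\end{equation}

\section{The geometry of O'Grady's tenfold}\label{geometry}

\subsection{The Hilbert square}

Let $Y=S^{[2]}$, and let $\nu:\cS=\Bl_\Delta(S\times S)\to Y$ be the double cover, with exceptional divisor $E$. For a class $a$ on $S$, write $a_0,a_1$ for its two pull-backs to $\cS$. The integral cohomology of $Y$ is torsion-free and even. For $a\in H^2(S,\Z)$, it contains classes characterized by
\begin{equation}\label{pullbacks}
\nu^*\mu(a)=a_0+a_1,\qquad \nu^*\delta=E,\qquad \nu^*o=\pt_0+\pt_1,\qquad \nu^*\theta(a)=a_0(a_1-E).
\end{equation}
If $a$ is the class of a smooth curve $A$, then $\theta(a)$ is the class of $A^{(2)}\subset Y$. We have
\begin{equation}\label{theta}
2\theta(a)=\mu(a)^2-(a\cdot a)\,o-\delta\mu(a).
\end{equation}
The classes $\mu(a)$ and $\delta$ generate $H^2(Y,\Z)$. By (\ref{theta}) and the integral basis of Qin and Wang \cite{QW}, the classes $\theta(a)$ and $o$ generate $H^4(Y,\Z)$. Modulo $2$ we have
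\begin{equation}\label{mod2}
y^2=\delta y\ \text{ for all }y\in H^2(Y),\qquad \delta^2\mu(a)=0,\qquad \textstyle\int_Y\delta^2o=1,\qquad o\,\theta(a)=0.
\end{equation}

\subsection{Known properties of the resolution}\label{known}

We recall results of \cite{OG} and \cite{LS}. The stable locus of $M$ is $M^s=X\smallsetminus D$. Its complement $\Sigma=Y^{(2)}$ parametrizes the sheaves $I_{\xi_1}\oplus I_{\xi_2}$ with $\xi_1,\xi_2\in Y$. Along the diagonal $Y\subset\Sigma$, the space $M$ is locally isomorphic to $\C^4\times\{A\in\mathfrak{sp}_4\mid A^2=0\}$. There $\Sigma$ is given by $\operatorname{rk}A\le1$, and $\pi$ adds the choice of a Lagrangian plane containing the image of $A$.

Thus $\Omega=\pi^{-1}(Y)$ is the bundle of Lagrangian planes $L\subset T_Y$, whose fibres are quadrics $Q^3$. Its normal bundle is $\Sym^2L$, in which $D$ corresponds to the cone $L/\pm1$ of tensors of rank at most $1$. We set $h=c_1(L^\vee)$ and $l=c_2(L)$; then $D_{|\Omega}=-2h$. The blow-up $\widehat D$ of $D$ along $\Omega$ is a $\PP^1$-bundle over $Y^{[2]}$. Its exceptional divisor $\PP(L)$ is the preimage of $\PP(T_Y)\subset Y^{[2]}$. We write
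$$X'=X\smallsetminus\Omega,\quad D'=D\smallsetminus\Omega,\quad \Sigma'=\Sigma\smallsetminus Y,\quad C=B\cap D,\quad C'=C\smallsetminus\Omega.$$
The fibre $\gamma$ of the $\PP^1$-bundle $D'\to\Sigma'$ has the same class as a line in $Q^3$. Let $\Sigma^\circ\subset\Sigma'$ be the set where $\xi_1\cap\xi_2=\emptyset$, and let $I=\Sigma'\smallsetminus\Sigma^\circ$.

The sheaves in $U$ have no cohomology. By \cite[Proposition 3.1.1]{OG}, those in $B\cap M^s$ are of the form
\begin{equation}\label{quot}
F=\ker(V\otimes\cO_S\twoheadrightarrow T),\qquad \dim V=2,\quad \operatorname{length}T=4.
\end{equation}
Such a sheaf is stable exactly when every non-zero vector of $V$ generates a subsheaf of $T$ of length at least $3$. The Donaldson--Uhlenbeck morphism $\rho$ on $X$ is an isomorphism on $U$ and maps $B\cup D$ onto $S^{(4)}$. Over the reduced cycles, $B$ is a $\PP^1$-bundle. Its fibre $\beta$ is the line of cross-ratios of four points of $\PP(V)$.

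Let $\eta\in S^{(4)}$ have $\ell$ distinct points. The fibre over $\eta$ in $M$ is irreducible of dimension $5-\ell$ \cite{Nagai}. Together with the description of $D$, this gives
\begin{equation}\label{fibres}
\dim\rho^{-1}(\eta)=5-\ell.
\end{equation}

By \cite{Rap}, $H^2(X,\Z)$ is the orthogonal sum of $\langle B,D\rangle$ and of an isometric copy $\mu(H^2(S,\Z))$ of the K3 lattice. The Fujiki constant is $945$, and
$$q(B)=-2,\quad q(B,D)=3,\quad q(D)=-6,\qquad B\cdot\beta=D\cdot\gamma=-2,\quad D\cdot\beta=3,\quad B\cdot\gamma=1.$$
The class $\mu(a)$ pulls back to $\mu(a)\otimes1+1\otimes\mu(a)$ on $Y\times Y$, and $\mu(H)$ defines $\rho$. Up to sign, $2B+D$ is the pull-back from $M$ of the determinant of cohomology \cite{Perego}. So it restricts to $\pm2\delta$ on $\Omega$.

Finally, $H^4(X,\Q)=\Sym^2H^2(X,\Q)$ by \cite{dCRS}, so $c_2(X)$ is a multiple of the dual form $q^\vee$. The Riemann--Roch polynomial $\binom{q/2+6}{5}$ of \cite{RO} gives $\int c_2\alpha^8=5040\,q(\alpha)^4$, while $\int q^\vee\alpha^8=3360\,q(\alpha)^4$. Hence $c_2(X)=\frac32q^\vee$ (see also \cite{BS}). If $(e_j)$ and $(e_j^*)$ are dual bases of $H^2(S,\Z)$, this reads
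\begin{equation}\label{c2}
c_2(X)=3\omega-3B^2-3BD-D^2\quad\text{modulo torsion},\qquad \omega=\tfrac12\sum\mu(e_j)\mu(e_j^*).
\end{equation}
Since the K3 lattice is even, $\omega$ is a polynomial with integer coefficients in the $\mu(e_j)$.

\subsection{Proof of Theorem \ref{bundle}}

\emph{Step 1: contracting $B$.} By Mongardi and Onorati \cite{MO}, the K\"ahler cone of $X$ is a chamber cut out in the positive cone by the walls $\alpha^\perp$, where $\alpha\in\operatorname{Pic}X$ satisfies $-4\le q(\alpha)<0$, or has divisibility $3$ and $-24\le q(\alpha)<0$. The walls through $\mu(H)$ have $\alpha\in\langle B,D\rangle\simeq A_2(-1)$. Such an $\alpha$ is proportional to a root of the system $G_2$ with simple roots $B$ and $D$. So near $\mu(H)$ the ample cone is given by $q(\cdot,B)>0$ and $q(\cdot,D)>0$.

For $n\gg0$, the class $n\mu(H)-3B-2D$ is therefore nef and big. It defines a contraction $f:X\to X_B$ of the ray of $\beta$, with exceptional locus $B$, through which $\rho$ factors.

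We use the following results of Kaledin \cite{Kaledin}. The variety $X_B$ has a finite stratification by symplectic leaves, the normalization of the closure of a leaf is a symplectic variety, and symplectic resolutions are semismall. Hamiltonian flows lift to $X$ and preserve $B$, so the pair $(X,B)$ is locally trivial along each leaf. In particular, over the open leaf of $f(B)=\operatorname{Sing}X_B$, the divisor $B$ is smooth with fibres $\PP^1$. The other leaves in $f(B)$ have dimension at most $6$.

\emph{Step 2: the normalization $N$ of $f(B)$ is $S^{[4]}$.} The map $N\to S^{(4)}$ is birational and crepant. The Hilbert--Chow morphism is divisorial of relative Picard number one, so $S^{[4]}$ is the only $\Q$-factorial terminalization of $S^{(4)}$. Hence there is a factorization $S^{[4]}\to N\to S^{(4)}$, in which one map is an isomorphism. The divisor $B$ contains curves lying in the quadrics $Q^3$. They are contracted by $\rho$ and not by $f$, so $N=S^{[4]}$.

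\emph{Step 3: the fibres do not jump.} Since $(2B+D)\cdot\beta=-1$, every effective cycle of class $\beta$ is reduced and irreducible. Let $\mathcal W$ be the normalized closure, in the Chow variety, of the family of general fibres $\beta$. Its normalized universal family $\mathcal P\to\mathcal W$ is a $\PP^1$-bundle \cite[II.2]{Kollar}, and $f$ induces a birational morphism $\mathcal W\to S^{[4]}$.

Suppose that this is not an isomorphism. As $S^{[4]}$ is smooth, the exceptional locus has a component of dimension $7$. Its general point lies over a leaf of dimension $d\le6$, over which the fibres of $f$ have some dimension $e$. By bend and break, only finitely many of our curves pass through two given points. So those in one fibre form a family of dimension at most $2e-2$, and $7\le d+2e-2$. Since $d$ is even and $f$ is semismall, we get $d+2e=10$ and $e\ge2$.

The preimage of the leaf then has a component of codimension $e$. As $\rho$ is semismall, the image of this component under $\rho$ has dimension at least $10-2e$. So some $e$-dimensional component $\Phi$ of a fibre of $f$ lies over a cycle $\eta$ with $\ell\ge5-e$ distinct points. By (\ref{fibres}), $\Phi$ is a component of $\rho^{-1}(\eta)$ and $\ell=5-e\le3$.

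However, $f$ contracts no component of $\rho^{-1}(\eta)$ to a point. Those lying in $D$ contain a curve of class $\gamma$. The remaining one contains the sheaves (\ref{quot}) with $T=\cO_W$, where $W$ is a curvilinear scheme with cycle $\eta$, embedded in $\PP^1$. By continuity from the reduced case, $f$ sends such a sheaf to the image of $W\in S^{[4]}$. This point varies, because $\ell\le3$. We have reached a contradiction, so $\mathcal W=S^{[4]}$.

Now $\mathcal P\to B$ is finite and birational. So $f_{|B}$ has one-dimensional fibres, and $\dim\operatorname{Sing}B\le7$. The hypersurface $B$ is then normal, and $B=\mathcal P$. \qed

\medskip
The cohomology of $S^{[4]}$ is torsion-free and even \cite{Markman2}, and $2B+D$ has degree $-1$ on $\beta$. By Leray--Hirsch, for every $p$,
\begin{equation}\label{Beven}
H^{\mathrm{odd}}(B)=0.
\end{equation}

\subsection{The intersection of the two divisors}

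Let $J=\cS\times_S\cS$, where $\cS\to S$ is the first projection. This smooth sixfold parametrizes the triples $(z_0,\xi_1,\xi_2)$ with $z_0\in\xi_1\cap\xi_2$. Write $z_0+z_j$ for the cycle of $\xi_j$. We denote by $a_0,a_1,a_2$ the corresponding pull-backs of a class $a$ on $S$, and by $E_1,E_2$ the two pull-backs of $E$.

The group $G=\Z/2$ exchanges $\xi_1$ and $\xi_2$, with fixed locus $\Delta_J\simeq\cS$. The equivariant map $\iota:J\to Y\times Y$ induces a homeomorphism $(J\smallsetminus\Delta_J)/G\simeq I$.

\begin{lemma}\label{C}
The scheme $C$ is integral and contains $\pi^{-1}(I)$. The map $D'\smallsetminus C'\to\Sigma^\circ$ is a bundle of affine lines. In $H^{\BM}_*(C',\Z)$ we have $(B+D)\cap[C']=[\pi^{-1}(I)]$.
\end{lemma}

\begin{proof}
Since $B\cdot\gamma=1$, exactly one component of $C$ dominates $\Sigma$, and it has multiplicity one. Any other component has dimension $8$ and is covered by curves $\gamma$. These are contracted by $\rho$ and not by $g$. So that component is the whole preimage under $g$ of the exceptional divisor of $S^{[4]}$. Then $C\cap\rho^{-1}(2z_0+z_1+z_2)$ is connected. But it maps onto the corresponding fibre of $\Sigma\to S^{(4)}$, which is the disjoint union of a line and a point. Hence $C$ is integral.

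It follows that, over $\Sigma^\circ$, the map $g_{|C}$ is $\pi$ followed by $\{\xi_1,\xi_2\}\mapsto\xi_1\cup\xi_2$. So $C$ contains no fibre of $\pi$ over $\Sigma^\circ$.

Let $\mathcal R=\pi_*\cO_{D'}(B)$. As $K_{D'}=\cO(D)$ and $K_{\Sigma'}$ is trivial, the tautological sequence is
$$0\to\cO_{D'}(B+D)\to\pi^*\mathcal R\to\cO_{D'}(B)\to0.$$
The equation of $C'$ is a section of $\mathcal R$. On $C'$ it gives a section of $\cO(B+D)$, which vanishes exactly on the fibres contained in $C'$. Its divisor is $m\,\pi^{-1}(I)$ for some $m\ge0$.

To find $m$, we intersect with $B\mu(H)^6$, which vanishes on $\Omega$. The Fujiki formula gives
$$\int_XB^2D(B+D)\mu(H)^6=\big(q(B)q(D,B+D)+2q(B,D)q(B,B+D)\big)\cdot15\,(H^2)^3=180\,(H^2)^3.$$
On the other hand, this number equals $\frac m2\int_J(2H_0+H_1+H_2)^6=180\,m\,(H^2)^3$. So $m=1$, and all the claims follow.
\end{proof}

\begin{lemma}\label{Omega}
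We have $B_{|\Omega}=h+\delta$. Over a reduced scheme $\{z,z'\}\in Y$, the fibre of $\Omega\smallsetminus B$ consists of the Lagrangian planes which are graphs of isomorphisms $T_zS\to T_{z'}S$. Moreover:
\begin{itemize}
\item[(i)] for $j\le4$, the kernel of $H^j(\Omega)\to H^j(\Omega\smallsetminus B)$ is $B\cdot H^{j-2}(\Omega)$;
\item[(ii)] $H^1(\Omega\smallsetminus B)=0$;
\item[(iii)] $H^3(\Omega\smallsetminus B)$ vanishes for $p$ odd, and injects into $H^3$ of the above fibre for $p=2$.
\end{itemize}
\end{lemma}

\begin{proof}
Section \ref{known} gives $B_{|\Omega}=h\pm\delta$. The quadric over $\{z,z'\}$ is not contained in $B$, since $g$ would map it finitely to a surface. So $\Omega\cap B$ is cut out by a non-zero section of $\Lambda^2T_Y^\vee\otimes\cO(\pm\delta)$. Pulled back to $S\times S\smallsetminus\Delta$, this section is an anti-invariant holomorphic $2$-form. Up to a scalar, it is therefore the difference of the two symplectic forms. This describes the fibre.

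The Pfaffian of this form is a non-zero section of $\cO(\pm2\delta)$. So the sign is $+$, and the Pfaffian vanishes to order one along the smooth exceptional divisor of $Y$. Thus $\Omega\cap B$ is a smooth family of quadric surfaces with simple degeneration, and monodromy exchanges the two rulings. By the Leray spectral sequence, $H^j(\Omega)\to H^j(\Omega\cap B)$ is bijective for $j\le2$.

The Gysin sequence now gives (i) and (ii), and identifies $H^3(\Omega\smallsetminus B)$ with the kernel of $B:H^2(\Omega)\to H^4(\Omega)$. An element $y+cB$ of this kernel, with $y\in H^2(Y)$, is determined by $c$, hence by its restriction to a fibre. For $p$ odd we have $c=0$, because $h^2=2l$ on $Q^3$.
\end{proof}

\section{The diagonal as a quaternionic degeneracy locus}\label{diagonal}

We construct below a $\mu_2$-gerbe $\cT$ over $M^s$ which carries a universal sheaf. Let $w_2\in H^2(M^s,\F_2)$ be its class, and let $w_3=\Sq^1w_2$. The aim of this section is the following result.

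\begin{prop}\label{taut}
Let $x\in H^*(X)$ be a class of odd degree with $x_{|D}=0$. Then $x_{|U}$ is zero if $p$ is odd, and is a polynomial in $w_2$ and $w_3$ if $p=2$.
\end{prop}

\subsection{Gluing along the discriminant form}

In this subsection $\vee$ is the derived dual, and $\pr$ is the projection along $S$.

\begin{lemma}\label{dual}
There are a $\mu_2$-gerbe $\cT\to M^s$, a universal sheaf $\cF$ on $S\times\cT$, a coherent sheaf $\cV$ on $\cT$ supported on $B$, and an exact triangle
$$\cF^\vee\xrightarrow{\ \psi\ }\cF\longrightarrow\pr^*\cV\longrightarrow\cF^\vee[1].$$
\end{lemma}

\begin{proof}
For $F\in M^s$, let $\mathbb DF$ be the cone of the evaluation map $R\Gamma(F^\vee)\otimes\cO_S\to F^\vee$. This is Mukai's reflection applied to $F^\vee$. For $F\in U$ we have $\mathbb DF\simeq F$.

Let $F$ be as in (\ref{quot}). Put $T^*=\mathcal Ext^2(T,\cO_S)$, so that $H^0(T^*)$ is dual to $H^0(T)\supset V$. The cohomology sheaves of $F^\vee$ are $V^\vee\otimes\cO_S$ and $T^*$. Its cohomology groups are $V^\vee$ and $V^\perp\subset H^0(T^*)$. So the cohomology sheaves of $\mathbb DF$, in degrees $0$ and $1$, are the kernel and the cokernel of $V^\perp\otimes\cO_S\to T^*$.

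Surjectivity and stability in (\ref{quot}) together say that
$$\dim(V\cap H^0(T_1))<\tfrac12\operatorname{length}T_1\qquad\text{for all subsheaves }0\ne T_1\subsetneq T.$$
This condition is preserved by taking orthogonals. Hence $\mathbb DF$ is a sheaf in $M^s$.

Applied to the universal sheaf on the moduli stack, $\mathbb D$ defines an endomorphism of $M^s$. It is the identity on $U$, hence everywhere. So $\mathbb D\cF\simeq\cF\otimes\pr^*\mathcal L$ for a line bundle $\mathcal L$ of weight $-2$. Let $\cT$ be the gerbe of trivializations of $\mathcal L$. The complex $R\pr_*\cF^\vee$ has amplitude $[0,1]$ and is acyclic on $U$. So it equals $\cV[-1]$ for a sheaf $\cV$ supported on $B$, and we obtain the triangle.
\end{proof}

Over $U$, the map $\psi$ is an isomorphism. It is skew, because the determinant is the only bilinear form on a bundle of $U$, up to a scalar. So on $U$, the classes $w_2$ and $w_3$ are the Stiefel--Whitney classes of the $SO(3)$-bundle associated with the fibre of $\cF$ at a point of $S$.

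By Jouanolou's trick \cite{Jou}, there is a bundle of affine spaces $\widetilde M\to M^s$ with affine total space. Let $\widetilde\cT$ be the pull-back of $\cT$.

\begin{lemma}\label{glue}
There are a vector bundle $N$ on $\widetilde\cT$ and a symplectic vector bundle $\cG$ on $S\times\widetilde\cT$, both of weight one, with an exact sequence
$$0\to\pr^*N\to\cG\to\cF\to0.$$
\end{lemma}

\begin{proof}
The sheaf $\cF$ is locally free outside a subset of codimension $3$. There it carries the meromorphic skew form $\psi^{-1}$. This induces a discriminant form on $\cF/\psi(\cF^\vee)=\pr^*\cV$, with values in $\pr^*(\cO(nB)/\cO)$ for some $n$. The latter sheaf has depth at least $2$ along the excluded subset, so the discriminant form extends over it. Since $\pr_*\cO=\cO$, it is the pull-back of a form on $\cV$.

We realize this form by a vector bundle on the base. Choose a general point $s\in S$. The restriction $\cF_s$ to $\{s\}\times\widetilde\cT$ has a resolution $d:A_1\to A_0$ by vector bundles, and is locally free outside codimension $3$. So the derived tensor square of $\cF_s$ is a sheaf of projective dimension at most $2$, and it is torsion-free. Hence its section $\psi_s$ is skew. As the base is affine, $\psi_s$ lifts to a skew map $\psi_0:A_0^\vee\to A_0$. The cone of $\psi_s$ is then the skew map
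$$b=\begin{pmatrix}\psi_0&d\\-d^\vee&0\end{pmatrix}:\ N=A_0^\vee\oplus A_1\longrightarrow N^\vee.$$
So $N^\vee/b(N)=\cV$. Where $\cF_s$ is locally free, $b$ is locally the orthogonal sum of $\psi_s$ and a non-degenerate form. Thus $b$ induces the given discriminant form on $\cV$.

Let $\cG$ be the fibre product of $\cF$ and $\pr^*N^\vee$ over $\pr^*\cV$. It fits into the required sequence, and also into a triangle $\cF^\vee\to\cG\to\pr^*N^\vee$. So this sheaf has Tor-amplitude in $[0,1]$, which means that it is locally free. Outside codimension $3$, it is the overlattice of $\cF^\vee\oplus\pr^*N$ given by the diagonal in $\pr^*\cV\oplus\pr^*\cV$. The form $\psi^{-1}\oplus(-b^{-1})$ is therefore regular and non-degenerate on $\cG$ there, and by Hartogs' theorem everywhere.
\end{proof}

\subsection{The classifying space}

Let $S_0$ be the complement of a small open ball in $S$. It has the homotopy type of a wedge of $22$ two-spheres. Let $\cB$ be the component of the trivial bundle in $\operatorname{Map}(S_0,BSO(3))$. The universal family defines a map $U\to\cB$.

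\begin{lemma}\label{classifying}
Evaluation at a point induces an isomorphism $H^{\mathrm{odd}}(BSO(3))\simeq H^{\mathrm{odd}}(\cB)$.
\end{lemma}

\begin{proof}
The space $\cB$ is the homotopy quotient of $22$ copies of the based loop group of $SU(2)$ by the conjugation action of $SO(3)$. We may replace the loop group by the affine Grassmannian $\mathrm{Gr}$ of $SL_2$ \cite[Chapter 8]{PS}. Its Schubert strata are the base point and equivariant affine bundles over $\PP^1=SO(3)/SO(2)$.

So each product stratum of $\mathrm{Gr}^{22}$ other than the base point is induced from an $SO(2)$-space paved by affine cells. Its equivariant cohomology with compact supports is even. Hence $H^*_{SO(3)}(\mathrm{Gr}^{22},\pt)$ is even.
\end{proof}

\subsection{Proof of Proposition \ref{taut}}

We use real and quaternionic $K$-theory twisted by $\mu_2$-gerbes \cite{DK}. Our gerbes carry vector bundles, so these theories are summands of the equivariant $K$-theory of frame bundles, and the usual index theory of families applies \cite{AS}. All spaces other than $\cB$ have the homotopy type of finite complexes.

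\emph{Step 1: a characteristic class.} Let $V_0$ and $V_1$ be quaternionic bundles on a space $T$, twisted by the same gerbe, of ranks $n$ and $n+4$. Then $\Hom_\HH(V_0,V_1)$ is an untwisted real vector bundle. The maps with a kernel of rank one form a submanifold of real codimension $20$. Its normal bundle $\Hom_\HH(\ker,\operatorname{coker})$ is canonically oriented, and the maps with larger kernel have codimension at least $48$. We obtain a class in $H^{20}(T,\Z)$. It is unchanged when a bundle is added to both $V_0$ and $V_1$, so it defines a natural class $\Theta(\kappa)$ for each twisted $KSp$-class $\kappa$ of rank $-4$. If $\kappa$ is the index of a family of operators which degenerates transversally, then $\Theta(\kappa)$ is the class of the degeneracy locus.

\emph{Step 2: the diagonal.} Fix a Ricci-flat K\"ahler metric on $S$. Choose Hermitian metrics on $\cF_{|U}$ and $\cG$ compatible with their symplectic forms. Let $F\in U$, and let $m\in\widetilde M$ lie over $F'\in M^s$. The tensor product $F\otimes\cG_m$ is then the complexification of a real bundle with connection. So the coupled Dirac operator, a multiple of $\bar\partial+\bar\partial^*$, is $\HH$-linear. Since $F$ has no cohomology, Lemma \ref{glue} gives
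$$H^j(F\otimes\cG_m)=H^j(F\otimes F')=\Ext^j(F,F').$$
The kernel of the operator is $\Hom(F,F')\oplus\Ext^2(F,F')$, and its cokernel is $\Ext^1(F,F')$. Its quaternionic index is $-4$. The kernel is zero if $F\ne F'$, and is the quaternionic line spanned by the identity if $F=F'$.

In the latter case, evaluation on the identity identifies $\Hom_\HH(\ker,\operatorname{coker})$ with $\Ext^1(F,F)$. The derivative of the operator in the variable $F$ becomes the Kodaira--Spencer isomorphism $T_FU\to\Ext^1(F,F)$. So the family degenerates transversally. Identifying the cohomology of $\widetilde M$ and $M^s$, we get
\begin{equation}\label{diag}
\Theta\big(\pr_!(\cF_{|U}\otimes\cG)\big)=\pm[\Delta]\in H^{20}(U\times M^s,\Z).
\end{equation}

\emph{Step 3: extension to $\cB$.} Factor $U\to\cB$, up to homotopy, through a connected finite complex $T$ having the same cohomology as $\cB$ in degrees at most $20$. The surface $S$ is spin. By the Thom isomorphism, $\pr_!$ maps the twisted groups $KSp^*(S\times T,S_0\times T)$ bijectively onto the twisted groups $KO^*(T)$. Consequently, restriction identifies the kernel of $\pr_!$ on $KSp(S\times T)$ with $KSp(S_0\times T)$.

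So the universal twisted quaternionic line bundle on $S_0\times T$ has a unique extension to a class $e$ on $S\times T$ with $\pr_!e=0$. The bundles of $U$ have no cohomology, so $\pr_!\cF_{|U}=0$. By uniqueness, $e$ pulls back to the class of $\cF_{|U}$. Hence (\ref{diag}) is the pull-back of $\Theta(\pr_!(e\otimes\cG))\in H^{20}(T\times M^s,\Z)$.

If $x_{|D}=0$, then $x$ lifts to $H^i_c(M^s)=H_{20-i}(M^s)$. The slant product of (\ref{diag}) with this lift is $\pm x_{|U}$. So $x_{|U}$ comes from $H^i(\cB)$, and we conclude by Lemma \ref{classifying}. \qed

\section{Equivariant cohomology of the boundary}\label{boundary}

\subsection{Pairs of disjoint subschemes}

\begin{lemma}\label{gysin}
For $j\le4$, the map $\iota_*:H^j(J)\to H^{j+4}(Y\times Y)$ is injective, unless $p=2$ and $j=4$. In that case its kernel has basis $[\Delta_J]$, $E_1^2$, $E_2^2$.
\end{lemma}

\begin{proof}
The kernel is the annihilator of the image of $\iota^*$ in degree $12-j$. The map $z_0:J\to S$ is smooth with fibre $S'\times S'$, where $S'$ is the blow-up of $S$ at a point. The Leray filtration of $H^*(J)$ has graded ring $H^*(S)\otimes H^*(S')\otimes H^*(S')$. By (\ref{pullbacks}), the classes $\mu(a)$, $\delta$, $o$, $\theta(a)$, $o\mu(a)$, $o^2$ have the following leading terms on $\cS$:
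$$1\otimes a,\qquad1\otimes E,\qquad1\otimes\pt,\qquad a\otimes(a-E),\qquad a\otimes\pt,\qquad2\,\pt\otimes\pt.$$
Multiply such classes from the two factors $Y$. In degrees at least $8$, we obtain as leading terms all tensors whose first factor is in $H^0(S)$ or $H^2(S)$. We also obtain, whenever $a\cdot b\ne0$ in $\F_p$,
$$\pt\otimes\pt\otimes\pt,\qquad\pt\otimes\pt\otimes(b-E),\qquad\pt\otimes(a-E)\otimes(b-E),\qquad2\,\pt\otimes\pt\otimes1,$$
and their images under $G$. The vectors $b-E$ with $b\ne0$ span $H^2(S')$, so $\iota^*$ is surjective in degrees $10$ and $12$.

A linear form on $H^2(S')^{\otimes2}$, evaluated on $(a-E)\otimes(b-E)$, is a function of $(a,b)$ which is affine in each variable. If it vanishes whenever $a\cdot b\ne0$, it is zero for $p$ odd, and a multiple of $1+a\cdot b$ for $p=2$. So in degree $8$ the cokernel of $\iota^*$ is zero for $p$ odd, and has dimension at most $3$ for $p=2$.

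Let $p=2$. We have $\iota_*[\Delta_J]=2[\Delta_Y]=0$. Also $\iota_*1=\sum\mu(e_j)\otimes\mu(e_j^*)$, so $\iota_*E_1^2=(\delta^2\otimes1)\iota_*1=0$ by (\ref{mod2}), and likewise for $E_2^2$. These three classes have independent restrictions to $S'\times S'$.
\end{proof}

For $p=2$, write $H^*(BG)=\F_2[\varepsilon]$, and let $\tr$ be the transfer. We recall Steenrod's description of $H_G^*(Y\times Y)$ \cite{SE}. It is the direct sum of the transfers, which are killed by $\varepsilon$, and of the free $\F_2[\varepsilon]$-module on the external squares $P(u)$, for $u$ in a basis of $H^*(Y)$. The map $P$ is additive modulo transfers. Transfers vanish on the diagonal, and for $y\in H^2(Y)$,
\begin{equation}\label{P}
P(y)_{|\Delta_Y}=\varepsilon^2y+y^2,\qquad\Sq^2P(y)=\varepsilon^2P(y)+\text{a transfer}.
\end{equation}
For every $p$, we have the exact sequence
\begin{equation}\label{seqI}
H^m(\Sigma')\longrightarrow H^m(\Sigma^\circ)\xrightarrow{\ r_I\ }H^{m-3}(I)\longrightarrow H^{m+1}(\Sigma').
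\end{equation}
The Gysin sequences of the fixed loci give $H^m(\Sigma')=H^m_G(Y\times Y)$ for $m\le7$ and $H^j(I)=H^j_G(J)$ for $j\le3$. For $m=8$ and $j=4$, one divides by $[\Delta_Y]$ and $[\Delta_J]$ respectively.

\begin{lemma}\label{Sigma}
For $p$ odd, $H^m(\Sigma^\circ)=0$ for all odd $m\le7$. For $p=2$:
\begin{itemize}
\item[(i)] the image of $r_I$ is zero for $m=3$, lies in $\langle\varepsilon^2\rangle$ for $m=5$, contains $\varepsilon^3$ for $m=6$, and lies in $\langle\varepsilon^4,\tr E_1^2\rangle$ for $m=7$;
\item[(ii)] $\varepsilon^4\ne0$ on $I$, and $\varepsilon^3P(\mu(a))=0$ on $\Sigma^\circ$ for all $a\in H^2(S)$;
\item[(iii)] $\varepsilon^8$ and $\varepsilon^4P(\delta)$ are linearly independent on $\Sigma^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p$ odd, use (\ref{seqI}), Lemma \ref{gysin} and $\iota_*[\Delta_J]=2[\Delta_Y]$.

Let $p=2$. The normal bundles of the fixed loci are $T_Y$ and $T_{\cS/S}$, with first Chern classes $0$ and $-E$. For $a\in H^*(S)$, the localization formula gives
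$$(\iota_*a_0)_{|\Delta_Y}=\varepsilon^4\,\nu_*(a_0)+\varepsilon^2\,\nu_*(a_0E)+\text{lower powers of }\varepsilon.$$
Here $\nu_*1=\nu_*E=0$, and $\nu_*a_0=\mu(a)$ for $a\in H^2(S)$. Comparing with (\ref{P}), we find that for $j\ge1$ and $a\in H^2(S)$,
\begin{equation}\label{iota}
\iota_*\varepsilon^j=0,\qquad\iota_*(\varepsilon^ja_0)=\varepsilon^{j+2}P(\mu(a)).
\end{equation}
The $G$-module $H^2(J)$ is the sum of $H^2(S)$ and a free module. So the kernel of $H^j_G(J)\to H^j(J)$ is spanned by $\varepsilon^2$ for $j=2$, and by $\varepsilon^4$ and the $\varepsilon^2a_0$ for $j=4$. With Lemma \ref{gysin}, this proves (i) for $m\le6$. Statement (ii) follows from (\ref{iota}), and from the fact that $\varepsilon^4\in H^4_G(J)$ is neither $0$ nor $[\Delta_J]$.

Finally, let $r\in H^4_G(J)$ be such that the non-equivariant class underlying $\iota_*r$ is a multiple of $[\Delta_Y]$. Restriction to $Y\times\{\pt\}$ shows that the multiple is zero, as $\nu$ has degree $2$. By Lemma \ref{gysin}, $r$ is the sum of a class $\varepsilon^2a_0$ and a combination of $[\Delta_J]$, $\tr E_1^2$ and $\varepsilon^4$. Hence $\iota_*r=\varepsilon^4P(\mu(a))$. This proves (i) for $m=7$, and (iii).
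\end{proof}

\subsection{Upper bound for the classes supported on the boundary}

By Lemma \ref{C}, restriction to the open subset $D'\smallsetminus C'$ of $B\cup D$ defines a map
$$\varphi:H^i_{B\cup D}(X)\to H^{i-2}(\Sigma^\circ).$$
Its composition with the coboundary $H^{i-1}(U)\to H^i_{B\cup D}(X)$ is the residue along $D$. For $r\in H^*(I)$, let $\pi^*r$ be the corresponding Borel--Moore class on $\pi^{-1}(I)\subset C'$. A class $\zeta\in H^*(\Sigma^\circ)=H^*(D'\smallsetminus C')$ extends to $\pi^{-1}(\Sigma^\circ)$. Therefore
\begin{equation}\label{bdry}
\text{the boundary of $\zeta$ in $H^{\BM}_*(C')$ is $\pi^*(r_I\zeta)$.}
\end{equation}

\begin{prop}\label{bound}
For odd $i\le9$, the map $\varphi$ is injective. So $H^i_{B\cup D}(X)=0$ if $p$ is odd. If $p=2$, then for $i=3,5,7,9$ respectively:
\begin{itemize}
\item[(i)] $\Image\varphi\cap\ker r_I$ lies in the span of $\varepsilon$, $\ 0$, $\ \varepsilon^5+\varepsilon P(\delta)$, $\ \varepsilon^3P(\delta)$;
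\item[(ii)] the dimension of $H^i_{B\cup D}(X)$ is at most $1$, $0$, $2$, $2$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Injectivity.} By (\ref{Beven}), $H^i_{B\cup D}(X)$ injects into the middle term of the exact sequence
$$H^{i-3}(\Sigma^\circ)\xrightarrow{r_\Omega}H^{i-6}(\Omega\smallsetminus B)\to H^i_{D\smallsetminus B}(X\smallsetminus B)\to H^{i-2}(\Sigma^\circ)\xrightarrow{r_\Omega}H^{i-5}(\Omega\smallsetminus B).$$
Here $r_\Omega$ is integration along the fibres of the link of $\Omega$ in $D$, which is the bundle of real lines in $L$. By Lemma \ref{Omega}, it remains to show that for $p=2$ the map $r_\Omega:H^6(\Sigma^\circ)\to H^3(\Omega\smallsetminus B)$ is non-zero.

The fibre of $\Omega\smallsetminus B$ over $\{z,z'\}$ retracts onto the sphere $S^3$ of unitary isomorphisms. The link over this sphere is the cycle $(S^3\times S^3)/\pm1$ in $\Sigma^\circ$, formed by small spheres in $T_zS$ and $T_{z'}S$. Filling in the first sphere gives a manifold in $\Sigma'$ bounded by this cycle, which meets $I$ transversally in $\RP^3$. So a class $\zeta$ with $r_I\zeta=\varepsilon^3$, which exists by Lemma \ref{Sigma}, takes the value $1$ on the cycle.

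\emph{Proof of (i).} A class in $\Image\varphi\cap\ker r_I$ comes from $H^*_G(Y\times Y)$ and is killed by $r_\Omega$. On the link we have $\varepsilon^4+h\varepsilon^2+l=0$. Using (\ref{P}), we get
$$r_\Omega(\varepsilon^3)=1,\quad r_\Omega(\varepsilon^5)=h,\quad r_\Omega(\varepsilon P(y))=y,\quad r_\Omega(\varepsilon^7)=h^2+l,\quad r_\Omega(\varepsilon^3P(\delta))=\delta B.$$
Now apply Lemma \ref{Omega} (i) and Lemma \ref{Sigma} (ii). The class $ch+y$ is a multiple of $B=h+\delta$ only if $y=c\delta$. The class $h^2+l$ is not in $B\cdot H^2(\Omega)$, since it is non-zero on $Q^3$, where $h^2=0$.

\emph{Proof of (ii).} By (i) and Lemma \ref{Sigma} (i), it is enough to show that no $\zeta\in\Image\varphi$ has $r_I\zeta=\tr E_1^2$. Suppose that one does. By (\ref{bdry}), the class $\pi^*\tr E_1^2$ then vanishes in $H^{\BM}_*(B\smallsetminus\Omega)$. We multiply it by $g^*c_2(H^{[4]})$, where $H^{[4]}$ is the tautological bundle, and push it forward to $S^{(4)}\smallsetminus\rho(\Omega)$.

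The ample class defining $f$ has degree one on $\gamma$. So where $z_0,z_1,z_2$ are distinct, $g$ maps the fibre $\gamma$ isomorphically onto the curve $\PP(T_{z_0}S)\subset S^{[4]}$. There $H^{[4]}$ has Chern roots $H_0$, $H_0+k$, $H_1$, $H_2$, with $k$ of degree one on $\gamma$. Hence the integral of $g^*c_2(H^{[4]})$ along $\gamma$ is a class
$$\kappa\in H^2(J\smallsetminus\Delta_J)=H^2(J),\qquad\kappa\equiv H_0+H_1+H_2\pmod{E_1,E_2}.$$
It follows that the image of $E_1^2\kappa$ under the map $2z_0+z_1+z_2:J\to S^{(4)}$ comes from $H_6(\rho(\Omega))$.

For a class $a$ on $S$, the sum of $a$ over the four points defines an integral class on $S^{(4)}$. It is divisible by $2$ on $\rho(\Omega)=\{2z+2z'\}$. So for all $b\in H^2(S)$,
$$\int_JE_1^2\,\kappa\,(b_1+b_2)(\pt_1+\pt_2)=0.$$
Under $J\to S^3$, the class $E_1^2$ pushes forward to the diagonal $z_0=z_1$, and $E_1^3$ and $E_1^2E_2$ push forward to zero. So the integral equals $H\cdot b$. As $H$ is primitive, this is a contradiction.
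\end{proof}

\subsection{The odd cohomology of the exceptional divisor}

By Totaro \cite[Theorem 1.1]{Totaro}, the cohomology of $Y^{[2]}$ is torsion-free and even. By Leray--Hirsch, $H^*(\widehat D)$ is free over $H^*(Y^{[2]})$ with basis $1,B$. Let $R$ be the image of $H^*(\widehat D)\to H^*(\PP(L))$, and let $\tau:\PP(L)\to\Omega$ be the projection. Since $D$ is obtained from $\widehat D$ by contracting along $\tau$, the Mayer--Vietoris coboundary $\partial$ and the map $\tau_*$ give, for odd $i$,
\begin{equation}\label{oddD}
H^i(D)\simeq\frac{H^{i-1}(\PP(L))}{R+H^{i-1}(\Omega)}\simeq\frac{H^{i-3}(\Omega)}{\tau_*R}.
\end{equation}
Half of the exceptional divisor of $Y^{[2]}$ restricts to the tautological class $t=c_1(\cO(-1))$. For $p$ odd, $R$ contains $t$, $B$ and $H^*(Y)$. So $R=H^*(\PP(L))$ and $H^{\mathrm{odd}}(D)=0$.

\begin{lemma}\label{D}
Let $p=2$.
\begin{itemize}
\item[(i)] We have $H^1(D)=H^3(D)=H^5(D)=0$. For $i=7,9$, every class in $H^i(D)$ is of the form $\partial(tu)$ with $u\in H^{i-3}(Y)$.
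\item[(ii)] For $y\in H^2(Y)$, the linear form $v\mapsto\int_\Omega v\,(l+\delta B)\,y$ vanishes on $\tau_*R$.
\end{itemize}
\end{lemma}

\begin{proof}
By \cite[Theorem 2.2]{Totaro}, the kernel of the push-forward from $\PP(T_Y)$ to $Y^{[2]}$ has a basis consisting of the classes $t^j(t^ku+t^{k-1}\Sq^2u+\dots+u^2)$, for $u$ in a basis of $H^{2k}(Y)$ and $0\le j\le3-k$. So it has half the total dimension. The image of the restriction map is the annihilator of this kernel, and is contained in it because the exceptional divisor is divisible by $2$. So the two spaces are equal.

Thus the ring $R$ contains $t$, $B$, the classes $ty+y^2=(t+\delta)y$ for $y\in H^2(Y)$, and the classes $t^2u+t\Sq^2u+u^2$ for $u\in H^4(Y)$. From $t^2+ht+l=0$ and $B=h+\delta$, we see that $R\cap H^*(\Omega)$ contains $B$ and
$$l'=t(t+B)+(t+\delta)\delta=l+\delta^2,\qquad(t+B)(t+\delta)y=(l+\delta B)y.$$
The integral over $\PP(L)$ of any element of $R$ is zero, which gives (ii).

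The space $\tau_*R$ is stable under multiplication by $B$ and $l'$. It contains $1$, all $y\in H^2(Y)$, and $hu+\Sq^2u$ for all $u\in H^4(Y)$. Since $H^*(\Omega)$ is free over $H^*(Y)$ with basis $1,B,l',Bl'$, we obtain (i).
\end{proof}

\section{Proof of Theorem \ref{main} and consequences}\label{proof}

For $p$ odd, the three statements of the introduction are already proved. Statement (A) holds because $H^{\mathrm{odd}}(D)=0$, (B) is Proposition \ref{taut}, and (C) follows from Proposition \ref{bound}. From now on $p=2$. As $X$ is simply connected, we take $i\in\{3,5,7,9\}$.

\subsection{Residues of the Stiefel--Whitney classes}

A class in $H^2(\Sigma)$ vanishes at a point of the diagonal, so its pull-back to $H^2_G(Y\times Y)$ is a transfer. Since $2B+D$ comes from $M$, it follows that $\varepsilon D=0$ on $D'$. So the factor $1+D$ in (\ref{sqres}) can be omitted whenever the residue is a multiple of $\varepsilon$.

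\begin{lemma}\label{ram}
In $H^*(D')$ we have $\res w_2=\varepsilon$, $\res w_3=\varepsilon^2$ and $\res\Sq^2w_3=\varepsilon^4$.
\end{lemma}

\begin{proof}
We have $H^1(D')=\langle\varepsilon\rangle$. By (\ref{sqres}), it suffices to show that $w_3$ does not extend to $X'$.

In a chart of $S$, take the four points $v,2v,-v,-2v$, with $v$ on a small $2$-sphere. Attach to them the points $0,\lambda,\infty,1$ of $\PP(V)$, with $\lambda$ in a small closed disc $\mathbb B$. The involution $v\mapsto-v$ is compensated by $z\mapsto\lambda/z$. We obtain a map $\RP^2\times\mathbb B\to B\smallsetminus\Omega$ which sends $\RP^2\times\partial\mathbb B$ into $M^s$.

On $\RP^2\times\partial\mathbb B$, the spaces $V$ form a twisted bundle, so $w_3=\Sq^1w_2(\PP(V))$. Over the torus $\RP^1\times\partial\mathbb B$, the bundle $\PP(V)$ is glued by the loop $\lambda\mapsto(z\mapsto\lambda/z)$, which generates $\pi_1(PGL_2(\C))$. So $w_2(\PP(V))$ is non-zero on this torus. Therefore $w_3$ is the top class of $\RP^2\times\partial\mathbb B$, and does not extend to $\RP^2\times\mathbb B$.
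\end{proof}

\begin{lemma}\label{poly}
Consider the residue $H^*(U)\to H^{*-1}(\Sigma^\circ)$.
\begin{itemize}
\item[(i)] The residues of $w_2$, $w_2^3$ and $w_2w_3^2$ are non-zero and lie in $\ker r_I$.
\item[(ii)] A non-zero polynomial in $w_2,w_3$ of odd degree at most $9$ has non-zero residue.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{sqres}), the class $w_2^2=\Sq^2w_2$ extends to a class $A\in H^4(X')$. Then $\Sq^2A$ extends $w_3^2$. The residues $\varepsilon$, $\varepsilon A$ and $\varepsilon\Sq^2A$ in (i) are defined on all of $D'$. Now $H^*(D')=H^*(\Sigma')\oplus B\cdot H^*(\Sigma')$, and $B$ vanishes on $D'\smallsetminus C'$. So they lie in $\ker r_I$.

By Proposition \ref{bound} (i), we have $\varepsilon A=c\,(\varepsilon^5+\varepsilon P(\delta))$ on $\Sigma^\circ$, for some $c\in\F_2$. On $U$, Wu's formulas give $\Sq^2w_3=w_2w_3$ and $\Sq^4(w_2w_3)=w_2^3w_3+w_3^3$. Taking residues and using (\ref{P}), we obtain
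$$\varepsilon^8=\varepsilon^4A+\varepsilon^2\Sq^2A=\Sq^2(\varepsilon^2A)=c\Sq^2(\varepsilon^6+\varepsilon^2P(\delta))=c\,\varepsilon^8.$$
So $c=1$ by Lemma \ref{Sigma} (iii). The residues of $w_3$, $w_2w_3$, $w_2^2w_3$, $w_2^3w_3$ and $w_3^3$ are then
$$\varepsilon^2,\qquad\varepsilon^4,\qquad\varepsilon^6+\varepsilon^2P(\delta),\qquad\varepsilon^8+\varepsilon^4P(\delta),\qquad\varepsilon^4P(\delta).$$
Lemma \ref{Sigma} (iii) gives (ii). It also gives the non-vanishing in (i), because the first, third and fifth of these classes are the residues in (i) multiplied by $\varepsilon$.
\end{proof}

The restriction to $U$ of a class on $X$ has residue zero. So Proposition \ref{taut} and Lemma \ref{poly} (ii) prove (B). For $i=3,5$, statement (A) is in Lemma \ref{D}. Statement (C) holds as well, because $H^3_{B\cup D}(X)$ is spanned by the coboundary of $w_2$ and $H^5_{B\cup D}(X)=0$. Hence
\begin{equation}\label{low}
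H^3(X)=H^5(X)=0.
\end{equation}

\subsection{Two secondary classes}

In degrees $7$ and $9$, the polynomials in $w_2,w_3$ account for one of the two dimensions allowed by Proposition \ref{bound}. The other comes from the following relation.

\begin{lemma}\label{relation}
On $M^s$ we have $w_3B^2=0$.
\end{lemma}

\begin{proof}
In twisted topological $K$-theory, write $[\cF]=\sum u_j\boxtimes\xi_j$, where $(u_j)$ is a basis of $K(S)$. The Mukai vector $(2,0,-2)$ is divisible by $2$, so all the $\xi_j$ have even rank. Hence the classes $c_1(\xi_j^\vee\otimes\xi_k)$ are divisible by $2$. We have
$$[T_{M^s}]=2-\sum\chi(u_j,u_k)\,\xi_j^\vee\otimes\xi_k.$$
The form $\chi$ is symmetric and even, so the sum can be written $\eta+\eta^\vee$ with $c_1(\eta)$ divisible by $2$. Modulo $2$, we get $c_2(M^s)=c_1(\eta)^2=0$. By (\ref{low}), $H^4(X,\Z)$ has no $2$-torsion. So (\ref{c2}) holds modulo $2$, and $B^2=\omega$ on $M^s$.

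It remains to show that $w_3\,\mu(a)=0$ for $a\in H^2(S,\Z)$. Choose $u\in K(S)$ with Chern character $a$. The twisted class $\pr_!(\cF\otimes u)$ has rank zero and first Chern class $\pm\mu(a)$; there is no ambiguity from torsion, as $H_1(M^s,\Z)=0$. So $\mu(a)$ is a permanent cycle in the twisted Atiyah--Hirzebruch spectral sequence. The differential $d_3$ is $\Sq^3_\Z$ minus multiplication by the integral Bockstein of $w_2$ \cite{ASe}. As $\Sq^3_\Z$ vanishes in degree $2$, we are done.
\end{proof}

\begin{prop}\label{inj}
For $i=7,9$, the map $H^i_{B\cup D}(X)\to H^i(X)$ is zero. Hence (C) holds.
\end{prop}

\begin{proof}
First we show that $\pi^*:H^*(I)\to H_*^{\BM}(C')$ is injective. If $\pi^*r=0$, then $r$ pushes forward to zero in $\Sigma'$, so $r=r_I\zeta$ for some $\zeta$. By (\ref{bdry}), $\zeta$ extends to $D'$. As in Lemma \ref{poly}, this gives $r=0$.

Let $w=w_3$ if $i=7$, and $w=\Sq^2w_3$ if $i=9$. By Lemma \ref{relation} and the Cartan formula, $wB^2=0$ on $M^s$. Let $[B]\in H^2_B(X)$ be the class with supports. Then $w\,(B+D)\,[B]\in H^i_{B\cap M^s}(M^s)$ maps to zero in $H^i(M^s)$. So it is the coboundary of some $\sigma\in H^{i-1}(U)$.

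The coboundary of $\sigma$ in $H_*^{\BM}((B\cup D)\smallsetminus\Omega)$ restricts to $w\,(B+D)\,[B]$ on $B\cap M^s$, and to $\res\sigma$ on $D'\smallsetminus C'$. So these two classes have the same boundary in $H_*^{\BM}(C')$. By Lemmas \ref{ram} and \ref{C}, the first boundary is
$$(\res w)\,(B+D)\cap[C']=\pi^*\varepsilon^{i-5}.$$
By (\ref{bdry}), the second is $\pi^*r_I(\res\sigma)$. Hence $r_I(\res\sigma)=\varepsilon^{i-5}$, which is non-zero by Lemma \ref{Sigma} (ii).

Together with Lemma \ref{poly} (i), this shows that $H^{i-1}(U)\to H^i_{B\cup D}(X)$ has rank at least $2$. By Proposition \ref{bound}, it is surjective.
\end{proof}

\subsection{Restriction to the exceptional divisor}

It remains to prove (A) for $i=7,9$. Let $x\in H^i(X)$. By (\ref{Beven}), we have $x_{|B}=0$. By Lemma \ref{D}, we can write $x_{|D}=\partial(tu)$ with $u\in H^{i-3}(Y)$.

\subsubsection*{Degree 9}

Since $x_{|B}=0$, we have $Bx=0$. So $Bu\in\tau_*R$ by (\ref{oddD}). For all $y\in H^2(Y)$, Lemma \ref{D} (ii) gives
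$$0=\int_\Omega Bu\,(l+\delta B)\,y=\int_Yuy.$$
Hence $u=0$.

\subsubsection*{Degree 7}

The space $\Sigma$ is obtained from $Y^{[2]}$ by contracting $\PP(T_Y)$ onto $Y$. Let $\partial_\Sigma$ be the corresponding coboundary, so that $x_{|D}=\pi^*\partial_\Sigma(tu)$. Let $\Gamma$ be the normalization of the closure of the graph of the union map $\Sigma\dashrightarrow S^{[4]}$. The morphism $(\pi,g)$ maps $C$ finitely and birationally onto this closure, so $\Gamma\to\Sigma$ factors through $C$. Since $x_{|C}=0$, the class $\partial_\Sigma(tu)$ vanishes on $\Gamma$.

\begin{lemma}\label{curves}
If $u\in H^4(Y)$ and $\partial_\Sigma(tu)$ vanishes on $\Gamma$, then $u\in\{0,o\}$.
\end{lemma}

\begin{proof}
The map $\Gamma\to\Sigma$ is defined for every K3 surface, and it is analytically locally trivial in families. So the hypothesis is preserved by parallel transport. Let $a\in H^2(S,\Z)$ be primitive with $a\cdot a>0$. After deforming $S$, we may assume that $a$ is the class of a smooth irreducible curve $A$. Put $K=A^{(2)}\subset Y$.

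Addition of divisors on $A$ embeds $K^{(2)}$ in the closure of the graph. The variety $K^{(2)}$ is normal and meets the smooth locus of this closure, so the embedding lifts to $\Gamma$. Hence $\partial_\Sigma(tu)$ vanishes on $K^{(2)}$. This means that $tu\in H^6(\PP(T_K))$ is the restriction of a class on $K^{[2]}$. As $\PP(T_K)$ is divisible by $2$ in $K^{[2]}$, we get
$$\int_Yu\,\theta(a)=\int_Ku=\int_{\PP(T_K)}tu=0.$$

By (\ref{theta}), the function $a\mapsto\int_Yu\,\theta(a)\in\F_2$ depends only on $a$ modulo $4$, and its third differences vanish. Every class modulo $4$ which is non-zero modulo $2$ contains a primitive vector of positive square. So the function vanishes outside $2H^2(S,\Z)$, and by taking third differences it vanishes identically. The classes $\theta(a)$ and $o$ span $H^4(Y)$, and $o\,\theta(a)=0$. Therefore $u\in\{0,o\}$.
\end{proof}

Suppose that $u=o$. Then
$$(\Sq^4x)_{|D}=\partial(t\,o^2+t^2\Sq^2o),$$
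which corresponds to $o^2+h\Sq^2o$ under (\ref{oddD}). Since $c_1(Y)=0$, the operation $\Sq^2$ vanishes on $H^6(Y)$. So by (\ref{mod2}),
$$\int_\Omega(o^2+h\Sq^2o)(l+\delta B)\,\delta=\int_Y\delta\Sq^2o=\int_Y\delta^2o=1.$$
By Lemma \ref{D} (ii), $(\Sq^4x)_{|D}\ne0$. But the restriction $H^{11}(X)\to H^{11}(D)$ is dual to $H^9_D(X)\to H^9(X)$, which is zero by Proposition \ref{inj}. Hence $u=0$.

\medskip
This proves (A). So $H^i(X,\F_p)=0$ for all primes $p$ and all odd $i\le9$, and by Poincar\'e duality for all odd $i$. Any $p$-torsion in $H^*(X,\Z)$ would contribute to $H^*(X,\F_p)$ in two consecutive degrees, so there is none. The ranks are given in \cite{dCRS}. This completes the proof of Theorem \ref{main}. \qed

\subsection{Consequences}

\begin{cor}
Let $X$ be a manifold of OG10 type.
\begin{itemize}
\item[(i)] The topological $K$-theory of $X$ is $K^0(X)\simeq\Z^{176904}$ and $K^1(X)=0$, and the Chern character is injective.
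\item[(ii)] If $X$ is projective of Picard number $r$, then $\operatorname{Br}(X)\simeq(\Q/\Z)^{24-r}$.
\item[(iii)] If a finite $p$-group acts on $X$ by automorphisms, then the $\F_p$-Betti numbers of its fixed locus add up to at most $176904$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), the Atiyah--Hirzebruch spectral sequence degenerates. For (ii), use the Kummer sequence and $H^3(X,\Z)=0$. Statement (iii) is Smith's inequality.
\end{proof}

\begin{rmk}
Theorem \ref{main} gives $H^*(X,\F_p)=H^*(X,\Z)\otimes\F_p$ for every prime $p$. So the hypothesis on $H^*(X,\Z)$ in \cite[Theorem 1.1]{Menet} always holds for OG10 type. In particular, for an automorphism of prime order $p$, the second page of the equivariant spectral sequence with coefficients in $\F_p$ is determined by the action on the cohomology lattice.
\end{rmk}

\end{document}
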